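\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
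\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\sS}{\mathsf S}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[From Kac's random walk to the Euler equations]{From Kac's random walk to the Euler equations without velocity cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the compressible Euler equations, for as long as their solution is smooth, from a gas of particles that move freely and collide according to Kac's random walk in small random cells. The number of collisions per particle is a power of the number of particles, the kinetic energy is quadratic, and no bound on large velocities is imposed or assumed. The cubic energy current, which obstructs the relative entropy method, is cancelled by weighting the many particle entropy with the local temperature.
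\end{abstract}

\maketitle

\section{Introduction}

Kac \cite{Kac56} introduced his random walk as a many particle system for which the passage to a macroscopic equation can be studied rigorously. For a spatially homogeneous gas this programme has been very successful, and Erbar \cite{Erb16} has shown that the balance between entropy and dissipation suffices to identify the limit. When the particles also move in space and collide very often, the expected macroscopic law is the compressible Euler system. Here the entropy approach is the relative entropy method of Yau \cite{Yau91}, carried out for a gas by Olla, Varadhan and Yau \cite{OVY93}. Their theorem has a well-known defect: the kinetic energy $|v|^2/2$ has to be replaced by a function with bounded gradient. The reason is that the true energy current is cubic in the velocity, whereas entropy relative to a Maxwellian controls only quadratic quantities. To the best of our knowledge this large velocity problem has remained open since \cite{OVY93}, even for an ideal gas with random collisions.

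In this article we solve it for the gas obtained by running Kac's random walk locally in space. We do not prove any bound on third moments. The main new tool is an entropy for the law of $N$ particles in which different regions of space carry different weights. When the weight is the temperature, the cubic term disappears from the entropy balance.

\subsection{Kac's random walk in space and its hydrodynamic limit}

Let $d\geq2$, $\T^d=\R^d/\mathbb Z^d$ and $\cX=\T^d\times\R^d$. A configuration is a point $\bz=(\bx,\bv)=(z_1,\dots,z_N)$ of $\cX^N$ with $z_i=(x_i,v_i)$. A collision with parameter $\omega\in S^{d-1}$ is the map $R_{ij}^\omega$ that replaces $v_i,v_j$ by
\[
v_i'=v_i-\big((v_i-v_j)\cdot\omega\big)\omega\;,\qquad v_j'=v_j+\big((v_i-v_j)\cdot\omega\big)\omega
\]
and changes nothing else. We write $\mathrm d\omega$ for the uniform probability measure on $S^{d-1}$ and $\ip{k}=(1+|k|^2)^{1/2}$.

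To localize the collisions we use a random grid $\cQ$. We draw a mesh $L\in\{1,\frac12,\dots,\frac1N\}$ from some law, partition $\T^d$ into cubes of side $L$, and translate the partition by an independent uniform vector. Probabilities and expectations over the grid are denoted by $\mathbf P$ and $\mathbf E$. With $n_Q$ the number of particles in the cell $Q$, we set
\begin{equation}\label{eq:aij}
a^\cQ_{ij}(\bx)=\sum_{Q\in\cQ}\frac{\one_{\{x_i,x_j\in Q\}}}{n_Q}\;,\qquad a_{ij}=\mathbf E\,a_{ij}^\cQ\;,\qquad J_{ij}(\bz,\omega)=a_{ij}(\bx)B(v_i-v_j,\omega)\;,
\end{equation}
where empty cells are omitted and $B$ is the collision kernel. We study the Markov process $(Z_t)_{t\geq0}$ on $\cX^N$ with generator
\begin{equation}\label{eq:generator}
\mathcal L\Phi(\bz)=\sum_iv_i\cdot\nabla_{x_i}\Phi(\bz)+\frac1\eps\sum_{i,j}\int\big[\Phi(R_{ij}^\omega\bz)-\Phi(\bz)\big]J_{ij}(\bz,\omega)\dd\omega\;.
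\end{equation}
Thus the particles move freely, and those in a common cell perform Kac's random walk at speed $1/\eps$. For $L=1$ the velocities follow the homogeneous walk of \cite{Erb16}, up to a change of time scale. The parameter $\eps$ is the Knudsen number and
\[r:=\mathbf EL\]
is the range of the interaction. Both $\eps$ and the law of $L$ depend on $N$.

\begin{assumption}\label{ass:kernel}
The kernel $B:\R^d\times S^{d-1}\to[0,\infty)$ is measurable and satisfies $B(k,\omega)=B(-k,\omega)=B(k-2(k\cdot\omega)\omega,\omega)$. There are $c_B>0$ and $s\geq0$ such that
\[
c_B^{-1}|k\cdot\omega|\ip{k}^{-s}\leq B(k,\omega)\leq c_B\ip{k}\;,\qquad |B(k,\omega)-B(k',\omega)|\leq c_B|k-k'|\;.
\]
\end{assumption}

This includes hard spheres, $B=|k\cdot\omega|$, and the Maxwellian kernel $B=1$.

\begin{assumption}\label{ass:scaling}
There is $\alpha\in(0,1)$ such that for all large $N$
\[
r\leq N^{-\alpha}\eps\;,\qquad \kappa:=\mathbf P\big(NL^d\geq N^\alpha\big)\geq N^\alpha\eps\;.
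\]
\end{assumption}

The first condition says that the interaction range is much shorter than the mean free path. The second one forces $\eps\leq N^{-\alpha}$ and asks that cells with many particles are not too rare.

The Euler equations of the monatomic ideal gas, for the density $\rho$, the velocity $u$ and the temperature $\theta$, read
\begin{equation}\label{eq:euler}
\begin{gathered}
\partial_t\rho+\dv(\rho u)=0\;,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla(\rho\theta)=0\;,\\
\partial_t\big(\rho(|u|^2+d\theta)\big)+\dv\big(\rho(|u|^2+(d+2)\theta)u\big)=0\;.
\end{gathered}
\end{equation}
To a solution we associate the local Maxwellian
\[
M_t(x,v)=\frac{\rho(t,x)}{(2\pi\theta(t,x))^{d/2}}\exp\Big(-\frac{|v-u(t,x)|^2}{2\theta(t,x)}\Big)\;.
\]
Writing $\cH(\cdot|\cdot)$ for the relative entropy, our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:kernel} and \ref{ass:scaling} hold. Let $(\rho,u,\theta)\in C^2([0,T]\times\T^d)$ solve \eqref{eq:euler} with $\rho,\theta>0$ and $\int\rho\dd x=1$. Let $\mu_t^N$ be the law of $Z_t$ and assume that
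\begin{equation}\label{eq:prepared}
\cH(\mu_0^N|M_0^{\otimes N})\leq N^{1-\alpha}\;.
\end{equation}
Then there is a constant $C$ such that for all large $N$ and all $t\in[0,T]$
\begin{equation}\label{eq:main-entropy}
\frac1N\cH(\mu_t^N|M_t^{\otimes N})\leq e^{C\sqrt{\log N}}N^{-\alpha/2}\;.
\end{equation}
Moreover, for every $\varphi\in C^1(\cX)$ with $|\varphi|+|\nabla\varphi|\leq\ip{v}^2$,
\begin{equation}\label{eq:main-lln}
\E\Big|\frac1N\sum_i\varphi\big(z_i(t)\big)-\int\varphi M_t\Big|\leq e^{C\sqrt{\log N}}N^{-\alpha/2}\;.
\end{equation}
\end{theorem}

In particular the empirical densities of mass, momentum and energy converge to the solution of \eqref{eq:euler} at an algebraic rate. No smallness is required of the solution, and $T$ is any time up to which it stays smooth. Condition \eqref{eq:prepared} holds for the local equilibrium $\mu_0^N=M_0^{\otimes N}$. Estimate \eqref{eq:main-entropy} is entropic propagation of chaos on the hydrodynamic time scale.

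\begin{example}\label{ex:regimes}
Assumption \ref{ass:scaling} holds in the following two regimes.

(i) \emph{Fixed density and weak noise.} Let $N=n^d$. Fix a random variable $\Lambda\geq1$ with finite mean such that $\mathbf P(\Lambda\geq y)\geq c_0y^{-q}$ for $y\geq1$ and some $c_0,q>0$. Put $L=1/\lceil n/\Lambda\rceil$ and $\eps=n^{-a}$ with any $a\in(0,1)$. Then $r\leq\mathbf E\Lambda/n$ and $\kappa\geq\mathbf P(\Lambda\geq2n^\alpha)$, so any $\alpha<\min\{\frac{1-a}d,\frac a{q+d}\}$ works. In microscopic units this is a gas of density one, observed for times of order $n$. Collisions occur at rate $n^{a-1}$, and a typical cell contains a bounded number of particles. This is the hydrodynamic scaling with weak noise of \cite{OVY93}.

(ii) \emph{Cells of fixed size.} Let $L=r$ be deterministic, and let $r$ and $\eps$ be comparable to any powers of $N$ with $N^{-1/d}\ll r\ll\eps\ll1$.
\end{example}

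We point out what the theorem does not cover. There is no interaction potential, so we do not recover the general pressure laws of \cite{OVY93}. The case $r\approx\eps$ is excluded, and \eqref{eq:prepared} is stronger than $\cH(\mu^N_0|M_0^{\otimes N})=o(N)$. Finally, we use Kac's normalization $1/n_Q$, under which the collision frequency of a particle does not grow with the local density.

\subsection{The temperature-weighted entropy}\label{sec:heuristics}

We first describe the idea heuristically for a kinetic equation $\cT f=\eps^{-1}Q(f)$, where $Q$ is the Boltzmann collision operator and
\[\cT=\partial_t+v\cdot\nabla_x\;.\]
Let $h(a|b)=a\log(a/b)-a+b\geq0$. The H-theorem gives $\ddt\int h(f|M)\leq-\int f\,\cT\log M$. The function $\cT\log M$ contains the term $|v|^2v\cdot\nabla\theta/(2\theta^2)$, which the entropy cannot control. But the H-theorem is local in $x$, so we may insert the weight $\theta$ and obtain
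\begin{equation}\label{eq:formal}
\ddt\int\theta\,h(f|M)\leq\int\Big[h(f|M)\,\cT\theta-f\,\theta\,\cT\log M\Big]\;.
\end{equation}
For $|v|\leq V$ the first term is bounded by $CV$ times the entropy, and the second one is the usual term of Yau's method. For $|v|>V$ we rewrite the integrand as
\[
(f\log f-f+M)\,\cT\theta-f\,\cT(\theta\log M)\;.
\]
In $\theta\log M$ the coefficient of $|v|^2$ is constant, so $\cT(\theta\log M)$ is only quadratic in $v$. The price is the entropy flux $|v|f\log f$. If $\log f\leq CV^2$, then for $|v|>V$ this flux is at most $CV|v|^2f$, which is again bounded by $CV$ times the entropy. One therefore expects a Gronwall estimate with growth factor $e^{CVT}$.

Two things are needed to implement this for particles. The first is a replacement for $\int\theta\,h(f|M)$, since the entropy of $N$ correlated particles is not an integral over space. We use a smooth version of
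\[
\int_0^\infty\big(\text{relative entropy of the particles seen in }\{\theta>\lambda\}\big)\dd\lambda\;.
\]
The role of $f$ is then played by the conditional density of one particle given the visible ones. The second is an upper bound for this density. We obtain it by observing the particles with an error of size $N^{-C}$, which almost commutes with the dynamics. This allows us to take $V$ of order $\sqrt{\log N}$. All other errors are negative powers of $N$ and thus absorb the factor $e^{CVT}$.

\subsection{Connection to the literature}

For the convergence of the homogeneous Kac walk we refer to \cite{Szn84,MM13}, and for the variational approach to \cite{Erb16} and the recent work \cite{BBO26}. Kac collisions in cells underlie Bird's simulation method \cite{Bir94}. Randomly shifted grids were used by Ihle and Kroll \cite{IK01}.

The closest earlier result is \cite{OVY93}, where velocities are bounded. Nachtergaele and Yau \cite{NY03} treat fermions with quadratic kinetic energy, but assume, among other things, Gaussian velocity tails along the evolution. For chains of oscillators \cite{BO14} there is no convective cubic current. Large velocities are likewise an obstacle for entropy methods at the kinetic level, see \cite[Chap.~6]{SR09}.

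A different route passes first to a kinetic equation and then uses smooth solutions close to local equilibrium, such as those of Caflisch \cite{Caf80}. It was followed by Lachowicz and Pulvirenti \cite{LP90} for stochastic particles, and by Deng, Hani and Ma \cite{DHM25} for deterministic hard spheres. It allows unbounded velocities, but the number of collisions per particle has to grow very slowly with $N$. Theorem \ref{thm:main} uses no intermediate kinetic equation.

Several ingredients of our proof have predecessors. Weighting the entropy with the temperature of the smooth solution is the device behind weak--strong uniqueness in continuum thermodynamics \cite{Daf79,FN12,BF18}. Entropies of spatial marginals and their boundary terms are classical tools for infinite particle systems, see e.g.~\cite{FFL94}. Formula \eqref{eq:area} below is a variant of the area theorem for erasure channels in coding theory \cite{AKB04,MMRU09}. The commutation of collisions with Maxwellian convolution goes back to \cite{TV99} and is the key to the chain rule in \cite{Erb16}.

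\subsection{Organization}

Section \ref{sec:prelim} contains basic estimates and the regularization of the law of the particles. The weighted entropy is constructed in Section \ref{sec:weighted}, and its dissipation inequality is proved in Section \ref{sec:balance}. In Section \ref{sec:convergence} we prove Theorem \ref{thm:main}, together with the local equilibrium estimate that it requires.

\section{Preliminaries}\label{sec:prelim}

From now on Assumptions \ref{ass:kernel} and \ref{ass:scaling} hold, the solution $(\rho,u,\theta)$ is fixed and $N$ is large. Constants $C$ depend only on $d,c_B,s,\alpha,T$ and this solution, unless stated otherwise. We often omit the indices $t$ and $N$, and we set
\[V=8\sqrt{\log N}\;.\]
Assumption \ref{ass:scaling} and $L\geq1/N$ imply
\begin{equation}\label{eq:scales}
\frac1N\leq r\leq N^{-2\alpha}\;,\qquad\frac{Nr+1}\eps\leq2N^{1-\alpha}\;,\qquad\frac r\kappa\leq\frac\eps\kappa\leq N^{-\alpha}\;.
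\end{equation}

\subsection{Relative entropy and local Maxwellians}

We identify absolutely continuous measures with their densities. Recall that $\cH(\mu|\nu)$ does not increase when the same Markov kernel is applied to $\mu$ and $\nu$, and that
\begin{equation}\label{eq:ent-ineq}
\int\Phi\dd\mu\leq\cH(\mu|\nu)+\log\int e^\Phi\dd\nu\;.
\end{equation}
We introduce the peculiar velocity, the traceless stress and the heat flux,
\[
c=\frac{v-u(t,x)}{\sqrt{\theta(t,x)}}\;,\qquad \sS(c)=c\otimes c-\frac{|c|^2}dI\;,\qquad \sq(c)=\frac12\big(|c|^2-d-2\big)c\;.
\]
Under $M_t$, the variable $c$ is a standard Gaussian vector independent of $x$.

\begin{lemma}\label{lem:maxwellian}
We have
\begin{equation}\label{eq:TlogM}
\theta\,\cT\log M=\theta\nabla u:\sS(c)+\sqrt\theta\,\nabla\theta\cdot\sq(c)\;,\qquad|\cT(\theta\log M)|\leq C\ip{v}^2\;.
\end{equation}
Moreover, $\int\cT M\dd v=0$ for all $(t,x)$, and $\int M_t\log M_t$ does not depend on $t$.
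\end{lemma}

\begin{proof}
With $\partial_t^u=\partial_t+u\cdot\nabla$, the equations \eqref{eq:euler} become $\partial_t^u\rho=-\rho\dv u$, $\partial_t^uu=-\nabla(\rho\theta)/\rho$ and $\partial_t^u\theta=-\frac2d\theta\dv u$. The first identity follows by inserting these and $\cT=\partial_t^u+\sqrt\theta\,c\cdot\nabla$ into
\[
\cT\log M=\frac{\cT\rho}\rho+\frac{c\cdot\cT u}{\sqrt\theta}+\frac{|c|^2-d}2\,\frac{\cT\theta}\theta\;.
\]
The bound follows from
\begin{equation}\label{eq:thetalogM}
\theta\log M=-\tfrac12|v|^2+u\cdot v+\text{a function of }(t,x)\;.
\end{equation}
The last two claims hold because $\sS$ and $\sq$ are orthogonal to $1$ and $|c|^2$ under the Gaussian measure.
\end{proof}

\begin{lemma}\label{lem:entropy-bounds}
Let $\bz$ have law $\mu$, let $H=\cH(\mu|M_t^{\otimes N})$, and let $c_i$ be the peculiar velocity of $z_i$. Then
\begin{equation}\label{eq:tail}
\E|\bv|^2\leq C(N+H)\;,\qquad\E\sum_i|c_i|^2\one_{\{|c_i|>V/2\}}\leq4H+C\;.
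\end{equation}
If $H\leq N$ and $|\varphi|\leq\ip{v}^2$, then
\begin{equation}\label{eq:lln}
\E\Big|\frac1N\sum_i\varphi(z_i)-\int\varphi M_t\Big|\leq C\sqrt{\frac{H+1}N}\;.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:tail}, apply \eqref{eq:ent-ineq} to $\frac14\sum|c_i|^2$ and to $\frac14\sum|c_i|^2\one_{\{|c_i|>V/2\}}$, and use
\[\int_{\{|c|>V/2\}}e^{|c|^2/4}M_t\leq Ce^{-V^2/32}=CN^{-2}\;.\]
For \eqref{eq:lln}, let $S=\sum_i(\varphi(z_i)-\int\varphi M_t)$. Since $\varphi$ has an exponential moment under $M_t$, there is $\tau_0>0$ such that $\log\int e^{\tau|S|}M_t^{\otimes N}\leq\log2+CN\tau^2$ for $0\leq\tau\leq\tau_0$. Apply \eqref{eq:ent-ineq} with $\tau=\tau_0\sqrt{(H+1)/(2N)}$.
\end{proof}

\subsection{The collision rates}

\begin{lemma}\label{lem:rates}
For all $\bx,\tilde\bx$ we have $a_{ij}=a_{ji}$ and
\[
\sum_ja_{ij}(\bx)=1\;,\quad\sum_ja_{ij}(\bx)|x_i-x_j|\leq\sqrt d\,r\;,\quad|a_{ij}(\bx)-a_{ij}(\tilde\bx)|\leq\sqrt d\,N\sum_l|x_l-\tilde x_l|\;.
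\]
\end{lemma}

\begin{proof}
The numbers $a_{ij}^\cQ\in[0,1]$ are symmetric, sum to one over $j$, and vanish if $|x_i-x_j|>\sqrt dL$. They are the same for $\bx$ and $\tilde\bx$ unless the grid separates some $x_l$ from $\tilde x_l$. Given $L$, this happens for a fixed $l$ with probability at most $\sqrt d|x_l-\tilde x_l|/L$.
\end{proof}

The map $R_{ij}^\omega=R_{ji}^\omega$ is an involution which acts orthogonally on $\bv$, and it leaves $J_{ij}=J_{ji}$ unchanged. Hence $|\bv|$ is conserved, the jump rates are bounded along each trajectory, and the process is well defined. For the same reason, uniform positions and independent standard Gaussian velocities form an invariant law. The entropy relative to this law does not increase and the energy is constant. Thus, for initial laws with finite energy and entropy, the density of $\mu_t$ satisfies
\begin{equation}\label{eq:second-law}
\int\mu_t\log\mu_t\leq\int\mu_0\log\mu_0\;.
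\end{equation}

\subsection{Regularization by convolution}\label{sec:regularization}

Except in Steps 2 and 3 of the proof of Theorem \ref{thm:main}, we assume that
\begin{equation}\label{eq:standing}
|\bv|\leq N\quad\mu_0\text{-almost surely}\;,\qquad\cH(\mu_0|M_0^{\otimes N})\leq4N^{1-\alpha}\;.
\end{equation}
The first condition costs nothing, since $|\bv|$ is typically of order $\sqrt N$. By conservation of energy and \eqref{eq:tail}, at all times $|\bv|\leq N$ and $\E|\bv|^2\leq CN$.

Let $\ell=N^{-7}$ and let $\gamma_1$ be the probability density on $\T^d$ proportional to $\exp(\ell^{-2}\sum_k\cos2\pi x_k)$. It satisfies
\[\gamma_1\leq C\ell^{-d}\;,\qquad|\nabla\log\gamma_1|\leq C\ell^{-2}\;,\qquad\int|x|^2\gamma_1\leq C\ell^2\;.\]
Let $\zeta_i$ have density $\gamma_1$ and let $\xi_i$ be standard Gaussian vectors in $\R^d$, all independent of each other and of the process. We define the blurred configuration $\tilde Z_t$ by
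\[
\tilde z_i=(\tilde x_i,\tilde v_i)=(x_i+\zeta_i,\,v_i+\ell^3\xi_i)\;.
\]
Its density is $F_t=\mu_t*\gamma^{\otimes N}$, where $\gamma$ is the density of $(\zeta_1,\ell^3\xi_1)$. Note that $\gamma\leq N^C$ and $\E\sum_i\ip{\tilde v_i}^2\leq CN$. We set
\[
H_t=\cH(F_t|M_t^{\otimes N})\;,\qquad D_t=\sum_{i,j}\iint J_{ij}\Big(\sqrt{F_t\circ R_{ij}^\omega}-\sqrt{F_t}\Big)^2\dd\omega\dd\bz\;,
\]
and $\cT^N=\partial_t+\sum_iv_i\cdot\nabla_{x_i}$.

\begin{lemma}\label{lem:blur}
\begin{itemize}
\item[(i)] $F$ is $C^1$ in $(t,\bz)$. For a constant $K$ depending on $N$ we have $F\geq K^{-1}e^{-K|\bv|^2}$ and $F+|\cT^NF|\leq Ke^{-|\bv|^2/K}$.
\item[(ii)] For every continuous $\Phi$ of polynomial growth,
\begin{equation}\label{eq:F-equation}
\begin{split}
\int\Phi\,\cT^NF={}&\frac1\eps\sum_{i,j}\E\int J_{ij}(Z,\omega)\big[\Phi(R_{ij}^\omega\tilde Z)-\Phi(\tilde Z)\big]\dd\omega\\
&+\ell^3\sum_i\E\big[\xi_i\cdot\nabla\log\gamma_1(\zeta_i)\,\Phi(\tilde Z)\big]\;.
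\end{split}
\end{equation}
\item[(iii)] $\Delta:=\sup_{i,j,\omega}|J_{ij}(Z,\omega)-J_{ij}(\tilde Z,\omega)|$ satisfies $\|\Delta\|_{L^2}\leq CN^{-4}$.
\item[(iv)] $H_0\leq CN^{1-\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $F_t(\bz)=\E\gamma^{\otimes N}(\bz-Z_t)$, and $Z_t$ stays in a compact set on which the rates are bounded and continuous. The claims follow from Dynkin's formula and the Gaussian form of $\gamma$ in $v$.

(ii) By (i) it suffices to consider $\Phi\in C_c^\infty$. We apply Dynkin's formula to $\Phi$ averaged over the noise. The transport part gives $\sum_i\E[v_i\cdot\nabla_{x_i}\Phi(\tilde Z)]$. We write $v_i=\tilde v_i-\ell^3\xi_i$. After an integration by parts, the first summand is the transport term in $\cT^N$. The second one gives the last term of \eqref{eq:F-equation}, after an integration by parts in $\zeta_i$. In the collision part, $\Phi$ is evaluated at the blurring of $R_{ij}^\omega Z$. The Gaussian vector $(\xi_l)_l$ is independent of $(Z,\zeta)$ and its law is invariant under $R_{ij}^\omega$. So this argument may be replaced by $R_{ij}^\omega\tilde Z$, as in the commutation lemma of \cite{TV99,Erb16}.

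(iii) By Lemma \ref{lem:rates}, Assumption \ref{ass:kernel} and $|\bv|\leq N$ we have $\Delta\leq CN^2\sum_l|\zeta_l|+C\ell^3\sum_l|\xi_l|$. Hence $\|\Delta\|_{L^2}\leq CN^3\ell$.

(iv) By Jensen's inequality $\int F_0\log F_0\leq\int\mu_0\log\mu_0$. Further, every $\varphi$ with $|\nabla\varphi|\leq\ip{v}^2$ satisfies
\begin{equation}\label{eq:unblur}
\E\sum_i|\varphi(\tilde z_i)-\varphi(z_i)|\leq C\ell\,\E\sum_i\ip{v_i}^2\leq C\;.
\end{equation}
Applying this to a multiple of $\log M_0$ gives $H_0\leq\cH(\mu_0|M_0^{\otimes N})+C$.
\end{proof}

\section{Partial observations and the weighted entropy}\label{sec:weighted}

\subsection{The entropy of a partial observation}

Let $F$ and $m$ be positive probability densities on $\cX^N$ and $\cX$, and let $\chi:\cX\to[r,1-r]$. Draw $\bz$ from $F$. Given $\bz$, draw independent marks $\sigma_i\in\{0,1\}$ which equal $1$ with probability $\chi(z_i)$. Particle $i$ is called \emph{visible} if $\sigma_i=1$. The \emph{observation} is $Y=(Y_1,\dots,Y_N)$, where $Y_i=z_i$ for visible particles and $Y_i=\dagger$ otherwise.

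We equip $\cX\cup\{\dagger\}$ with Lebesgue measure plus a unit mass at $\dagger$. For a density $p$ on $\cX$, let $p^\chi$ be the density that equals $\chi p$ on $\cX$ and $p^\dagger:=\int(1-\chi)p$ at $\dagger$. Let $G$ be the density of $Y$ and put $\Pi=(m^\chi)^{\otimes N}$. We define
\[
\cH_\chi(F|m)=\cH(G|\Pi)\;,\qquad\Psi_\chi(\bz)=\E\Big[\log\frac{G(Y)}{\Pi(Y)}\;\Big|\;\bz\Big]\;.
\]
We also allow $\chi\equiv1$, in which case $Y=\bz$, $G=F$ and the point $\dagger$ is dropped. Since $G$ and $\Pi$ are the images of $F$ and $m^{\otimes N}$ under one Markov kernel,
\begin{equation}\label{eq:data}
0\leq\cH_\chi(F|m)\leq\cH_1(F|m)=\cH(F|m^{\otimes N})\;.
\end{equation}

For $\chi\not\equiv1$, let $p_i$ be the conditional density of $z_i$ given $Y_{-i}=(Y_l)_{l\neq i}$. It is a random density on $\cX$ whose mean is the density of $z_i$. With $G_{-i}$ the density of $Y_{-i}$, we have
\begin{equation}\label{eq:factor}
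G(Y)=G_{-i}(Y_{-i})\,p_i^\chi(Y_i)\;.
\end{equation}
We put $b_i=p_i^\dagger/m^\dagger\in[r,1/r]$ and define the \emph{local entropy density}
\begin{equation}\label{eq:local-entropy}
e_\chi(z)=\sum_i\E\,h\big(p_i(z)\,\big|\,b_im(z)\big)\geq0\;.
\end{equation}

\begin{lemma}[First variation]\label{lem:variation}
Let $F,m,\chi$ be $C^1$ functions of a real parameter, with derivatives $\dot F,\dot m,\dot\chi$. Assume, uniformly in the parameter, that $F$ and $m$ are bounded above and below by Gaussians in the velocities, that $|\dot F|$ is bounded by a Gaussian, and that $\dot m/m$ and $\dot\chi$ grow at most polynomially. Then the derivative of $\cH_\chi(F|m)$ equals
\[
\int\Psi_\chi\dot F-\sum_i\E\Big[\Big(\chi\frac{\dot m}m\Big)(z_i)+\frac{1-\chi(z_i)}{m^\dagger}\int(1-\chi)\dot m\Big]+\int\dot\chi\,e_\chi\;.
\]
For $\chi\equiv1$ the terms containing $1-\chi$ or $\dot\chi$ are absent.
\end{lemma}

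\begin{proof}
The densities $G$ and $\Pi$ inherit two-sided Gaussian bounds, so we may differentiate under the integral. As $\int\dot G=0$, the derivative is
\[\int\dot G\log(G/\Pi)-\int G\,\dot\Pi/\Pi\;.\]
By the product rule this is a sum of contributions from $\dot F$, from $\dot m$, and from each of the $N$ copies of $\chi$. The first two give the first two terms of the formula.

Now vary only the copy of $\chi$ that is used for particle $i$. This changes neither $G_{-i}$ nor $p_i$. By \eqref{eq:factor}, $\cH(G|\Pi)$ is a constant plus the expectation of
\[
\cH(p_i^\chi|m^\chi)=\int\chi\,p_i\log\frac{p_i}m+p_i^\dagger\log\frac{p_i^\dagger}{m^\dagger}\;.
\]
The derivatives of $p_i^\dagger$ and $m^\dagger$ are $-\int\dot\chi p_i$ and $-\int\dot\chi m$. So the derivative of the last expression is
\[
\int\dot\chi\Big[p_i\log\frac{p_i}m-p_i(\log b_i+1)+b_im\Big]=\int\dot\chi\,h(p_i|b_im)\;.\qedhere
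\]
\end{proof}

\subsection{Integration over the level sets of the temperature}

Let $\eta:\R\to[0,1]$ be smooth and non-decreasing, with $\eta=0$ on $(-\infty,-1]$ and $\eta(y)+\eta(-y)=1$. Put $\theta_-=\frac12\min\theta$ and $\theta_+=2\max\theta$. For $\lambda\in[\theta_-,\theta_+]$ we define
\[
\chi_\lambda(t,x)=r+(1-2r)\,\eta\Big(\frac{\theta(t,x)-\lambda}r\Big)\;,
\]
a smoothed indicator function of $\{\theta>\lambda\}$. All integrals over $\lambda$ are taken over $[\theta_-,\theta_+]$. For a quantity $\Phi_\chi$ depending on $\chi$ we write
\[
\Av[\Phi_\chi]=w\,\Phi_1+\frac1{1-2r}\int\Phi_{\chi_\lambda}\dd\lambda\;,\qquad w=\theta_--\frac{r(\theta_+-\theta_-)}{1-2r}\geq\frac{\theta_-}2\;.
\]
Since $\int\eta((\theta-\lambda)/r)\dd\lambda=\theta-\theta_-$, the choice of $w$ gives
\begin{equation}\label{eq:layer}
\Av[\chi]=\theta\;.
\end{equation}
Moreover, it is immediate from the definition that
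\begin{gather}
\cT\chi_\lambda=|\partial_\lambda\chi_\lambda|\,\cT\theta\;,\qquad\int|\partial_\lambda\chi_\lambda|\dd\lambda=1-2r\;,\label{eq:chi1}\\
\int\chi_\lambda(1-\chi_\lambda)\dd\lambda\leq Cr\;,\qquad\int|\chi_\lambda(t,x)-\chi_\lambda(t,x')|\dd\lambda\leq C|x-x'|\;.\label{eq:chi2}
\end{gather}

\begin{definition}
The \emph{weighted entropy} of the particle system at time $t$ is
\[\cR_t=\Av\big[\cH_\chi(F_t|M_t)\big]\;.\]
\end{definition}

From now on $Y$, $p_i$, $e_\chi$ and $\Psi_\chi$ refer to $F=F_t$ and $m=M_t$. We realize $Y$ as the observation of $\tilde Z_t$, the marks being generated by further independent uniform variables.

\begin{lemma}\label{lem:weighted}
We have $wH_t\leq\cR_t\leq CH_t$ and
\begin{equation}\label{eq:area}
\iint|\partial_\lambda\chi_\lambda|\,e_{\chi_\lambda}\dd z\dd\lambda\leq H_t\;.
\end{equation}
Moreover, $p_i\leq N^C$ everywhere.
\end{lemma}

\begin{proof}
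The first claim follows from \eqref{eq:data}. As $\partial_\lambda\chi_\lambda\leq0$, Lemma \ref{lem:variation} shows that the left side of \eqref{eq:area} is the difference of the values of $\cH_{\chi_\lambda}(F_t|M_t)$ at $\lambda=\theta_-$ and $\lambda=\theta_+$. By \eqref{eq:data} this is at most $H_t$. Finally, $(\zeta_i,\xi_i)$ is independent of $(Z_t,Y_{-i})$, so $p_i$ is a mixture of translates of $\gamma$.
\end{proof}

\section{The dissipation inequality for the weighted entropy}\label{sec:balance}

In this section we prove a rigorous counterpart of \eqref{eq:formal}. It involves only the current carried by the particles of moderate speed,
\[
\cJ_t=\E\sum_i\big(\one_{\{|c|\leq V\}}\,\theta\,\cT\log M\big)(\tilde z_i)\;.
\]

\begin{proposition}\label{prop:balance}
Assume \eqref{eq:standing}. Then $\cR$ is $C^1$ on $[0,T]$ and
\[
\ddt\cR_t+\frac w\eps D_t\leq-\cJ_t+CVH_t+CV^2N^{1-\alpha}\;.
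\]
\end{proposition}

\begin{proof}
The quantity $\cH_\chi(F|m)$ does not change if $F$, $m$ and $\chi$ are all composed with the volume preserving map $(x,v)\mapsto(x+\tau v,v)$, applied to each particle. We do this at time $t+\tau$ and differentiate at $\tau=0$. By Lemma \ref{lem:blur}(i), Lemma \ref{lem:variation} applies, with $\dot F=\cT^NF$, $\dot m=\cT M$ and $\dot\chi=\cT\chi$. At $\tau=0$ the function $\chi$ does not depend on $v$, so $\int(1-\chi)\cT M=0$ by Lemma \ref{lem:maxwellian}. Using \eqref{eq:layer} and \eqref{eq:chi1} we obtain
\[
\ddt\cR_t=\cI_t+\Av\Big[\int\Psi_\chi\,\cT^NF\Big]\;,
\]
where
\[
\cI_t=\frac1{1-2r}\iint|\partial_\lambda\chi_\lambda|\,\cT\theta\;e_{\chi_\lambda}\dd z\dd\lambda-\E\sum_i(\theta\,\cT\log M)(\tilde z_i)\;.
\]
The two terms are estimated in Lemmas \ref{lem:transport} and \ref{lem:collisions} below.
\end{proof}

\subsection{Transport and large velocities}

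\begin{lemma}\label{lem:transport}
We have $\cI_t\leq-\cJ_t+CV(H_t+1)$.
\end{lemma}

\begin{proof}
We split the $z$-integral in $\cI_t$. On $\{|c|\leq V\}$ we have $|\cT\theta|\leq CV$. Since $e_\chi\geq0$, this region contributes at most $CVH_t$ by \eqref{eq:area}.

On $\{|c|>V\}$ we write
\[
h(p_i|b_iM)=-p_i\log M+g_i\;,\qquad g_i=p_i\log p_i-p_i\log b_i-p_i+b_iM\;.
\]
The mean of $p_i$ is the density of $\tilde z_i$ for every $\lambda$. By \eqref{eq:chi1}, the terms $-p_i\log M$ thus contribute exactly $-\E\sum_i(\one_{\{|c|>V\}}\log M\,\cT\theta)(\tilde z_i)$. Adding the last term of $\cI_t$ gives
\[
-\cJ_t-\E\sum_i\big(\one_{\{|c|>V\}}\,\cT(\theta\log M)\big)(\tilde z_i)\leq-\cJ_t+C(H_t+1)\;,
\]
by \eqref{eq:TlogM} and \eqref{eq:tail}. This is the step in which the cubic terms cancel.

It remains to estimate $g_i$. By Lemma \ref{lem:weighted}, $p_i\log p_i\leq Cp_i\log N$. In the other direction we use $-p\log p\leq p\log(1/\pi)+\pi$ with $\pi=N^{-2}e^{-|c|}$. Since $b_i\in[1/N,N]$, we get
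\[
|g_i|\leq Cp_i(\log N+|c|)+N^{-2}e^{-|c|}+NM\;.
\]
On $\{|c|>V\}$ we have $|\cT\theta|\leq C|c|$ and $\log N\leq V|c|$, and therefore
\[
|g_i\,\cT\theta|\leq CV|c|^2p_i+C|c|\big(N^{-2}e^{-|c|}+NM\big)\;.
\]
The integral of the last term over $\{|c|>V\}$ is at most $CN^{-2}$. We take expectations, sum over $i$, and integrate in $\lambda$ using \eqref{eq:chi1}. By \eqref{eq:tail}, the terms $g_i$ contribute at most $CV(H_t+1)$.
\end{proof}

\subsection{Collisions}

\begin{lemma}\label{lem:collisions}
We have
\[
\Av\Big[\int\Psi_\chi\,\cT^NF\Big]\leq-\frac w\eps D_t+CN^{1-\alpha}\log N\;.
\]
\end{lemma}

\begin{proof}
We insert $\Phi=\Psi_\chi$ into \eqref{eq:F-equation}, for $\chi=\chi_\lambda$ or $\chi\equiv1$. The law of the marks depends only on the positions $\tilde\bx$, which collisions do not change. Let $Y^{ij\omega}$ be the observation of $R_{ij}^\omega\tilde Z$ made with the same marks as $Y$. Then
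\begin{equation}\label{eq:three-terms}
\int\Psi_\chi\,\cT^NF=\frac1\eps\big(A_\chi-A'_\chi\big)+A''_\chi\;,
\end{equation}
where $A''_\chi$ is the last term of \eqref{eq:F-equation} and, with $U_\chi(\bz)=\sum_l(\chi\log M)(z_l)$,
\begin{align*}
A_\chi&=\sum_{i,j}\E\int J_{ij}(Z,\omega)\log\frac{G(Y^{ij\omega})}{G(Y)}\dd\omega\;,\\
A'_\chi&=\sum_{i,j}\E\int J_{ij}(Z,\omega)\big[U_\chi(R_{ij}^\omega\tilde Z)-U_\chi(\tilde Z)\big]\dd\omega\;.
\end{align*}
Pairs of invisible particles do not contribute to $A_\chi$. The other pairs will be estimated in terms of
\[
\cN_\chi=\E\sum_{i,j}a_{ij}(\tilde\bx)\ip{\tilde v_i}\one_{\{\sigma_i\neq\sigma_j\}}\;.
\]

\smallskip
\emph{Step 1: Pairs of visible particles.}
The true rate is not a function of $Y$, so we compare it with one that is. Let $\hat a_{ij}$ be given by \eqref{eq:aij} for the positions $\tilde\bx$, counting only the visible particles, and set
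\[
\hat J_{ij}=\hat a_{ij}B(\tilde v_i-\tilde v_j,\omega)+N^{-2}\;.
\]
For $J\geq0$ and $\hat J,y>0$ we have $J\log y\leq\hat J(y-1)+h(J|\hat J)$. We apply this with $y=\sqrt{G(Y^{ij\omega})/G(Y)}$. On the set of observations where $i$ and $j$ are visible, $R_{ij}^\omega$ is a measure preserving involution that leaves $\hat J_{ij}$ invariant. Hence the contribution of these pairs to $A_\chi$ is at most
\begin{equation}\label{eq:visible}
-\sum_{i,j}\iint_{\{i,j\text{ visible}\}}\hat J_{ij}\Big(\sqrt{G\circ R_{ij}^\omega}-\sqrt G\Big)^2+2\sum_{i,j}\E\,\sigma_i\sigma_j\int h\big(J_{ij}(Z,\omega)\big|\hat J_{ij}\big)\dd\omega\;.
\end{equation}
Now $h(J|\hat J)\leq(\hat J-J)_++(J-\hat J)_+^2/\hat J$ and $\hat a_{ij}\geq a_{ij}(\tilde\bx)$. Therefore
\[
h\big(J_{ij}(Z,\omega)\big|\hat J_{ij}\big)\leq C\big(\hat a_{ij}-a_{ij}(\tilde\bx)\big)\big(\ip{\tilde v_i}+\ip{\tilde v_j}\big)+N^{-2}+\Delta+N^2\Delta^2\;.
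\]
By Lemma \ref{lem:blur}(iii), the last three terms contribute at most $C$ in total. For the first one, consider a cell $Q$ with $n_Q$ particles, of which $\hat n_Q\geq1$ are visible. Then
\[
\sum_{i,j\in Q}\sigma_i\sigma_j\Big(\frac1{\hat n_Q}-\frac1{n_Q}\Big)\ip{\tilde v_i}=\frac{n_Q-\hat n_Q}{n_Q}\sum_{i\in Q}\sigma_i\ip{\tilde v_i}=\frac1{n_Q}\sum_{i,j\in Q}\sigma_i(1-\sigma_j)\ip{\tilde v_i}\;.
\]
Summing over the cells and averaging over the grid, we find that the second sum in \eqref{eq:visible} is at most $C(\cN_\chi+1)$. For $\chi\equiv1$ all particles are visible and $\hat J_{ij}\geq J_{ij}(\tilde Z,\omega)$, so that
\begin{equation}\label{eq:A1}
A_1\leq-D_t+C\;.
\end{equation}

\smallskip
\emph{Step 2: Pairs with one visible particle.}
If $\sigma_i=1$ and $\sigma_j=0$, then $Y^{ij\omega}$ differs from $Y$ only in the velocity of particle $i$. By \eqref{eq:factor} and Lemma \ref{lem:weighted},
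\[
\log\frac{G(Y^{ij\omega})}{G(Y)}=\log\frac{p_i(\tilde x_i,\tilde v_i')}{p_i(\tilde z_i)}\leq C\log N-\log p_i(\tilde z_i)\;.
\]
Let $\pi$ be $N^{-2}$ times the centred Gaussian density on $\R^d$ with covariance $N^2I$. Then
\[
-\log p_i(\tilde z_i)\leq C\log N+\frac{|\tilde v_i|^2}{N^2}+\frac{\pi(\tilde v_i)}{p_i(\tilde z_i)}\;,\qquad\E\frac{\pi(\tilde v_i)}{p_i(\tilde z_i)}=N^{-2}\;.
\]
Put $W_i=2\sigma_i\sum_j(1-\sigma_j)\int J_{ij}(Z,\omega)\dd\omega$. We have $W_i\leq CN$ because $|\bv|\leq N$, and $\E\sum_iW_i\leq C(\cN_\chi+1)$ by Lemma \ref{lem:blur}(iii). So the pairs with one visible particle contribute to $A_\chi$ at most
\[
C\log N\;\E\sum_iW_i+CN\sum_i\Big(\frac{\E|\tilde v_i|^2}{N^2}+N^{-2}\Big)\leq C(\cN_\chi+1)\log N\;.
\]
Together with Step 1 this gives
\begin{equation}\label{eq:Achi}
A_{\chi_\lambda}\leq C(\cN_{\chi_\lambda}+1)\log N\;.
\end{equation}

\smallskip
\emph{Step 3: Integration over $\lambda$.}
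Write $\chi^i=\chi_\lambda(t,\tilde x_i)$. Given $\tilde Z$, the probability that $\sigma_i\neq\sigma_j$ is at most
\[
\chi^i(1-\chi^j)+\chi^j(1-\chi^i)\leq|\chi^i-\chi^j|+2\chi^i(1-\chi^i)\;.
\]
By \eqref{eq:chi2} and Lemma \ref{lem:rates},
\[
\int\cN_{\chi_\lambda}\dd\lambda\leq C\,\E\sum_{i,j}a_{ij}(\tilde\bx)\ip{\tilde v_i}\big(|\tilde x_i-\tilde x_j|+r\big)\leq CNr\;.
\]
With \eqref{eq:A1} and \eqref{eq:Achi} we conclude that $\Av[A_\chi]\leq-wD_t+C(Nr+1)\log N$.

\smallskip
\emph{Step 4: The term $A'_\chi$.}
By \eqref{eq:layer} we have $\Av[U_\chi]=\sum_l(\theta\log M)(z_l)$. By \eqref{eq:thetalogM} and the conservation of energy and momentum, a collision changes this sum by $(u(\tilde x_i)-u(\tilde x_j))\cdot(\tilde v_i'-\tilde v_i)$. Thus, by Lemmas \ref{lem:rates} and \ref{lem:blur}(iii),
\[
\big|\Av[A'_\chi]\big|\leq C\,\E\sum_{i,j}\Big(a_{ij}(\tilde\bx)|\tilde x_i-\tilde x_j|\ip{\tilde v_i}^2+\Delta\ip{\tilde v_i}\Big)\leq C(Nr+1)\;.
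\]

\smallskip
\emph{Step 5: The term $A''_\chi$.}
We have $G\leq N^{CN}$, and $\Pi(Y)\geq N^{-CN}e^{-C|\tilde\bv|^2}$ because $r\geq1/N$. So the positive part of $\log(G/\Pi)(Y)$ has $L^2$ norm at most $CN^2$. The square of its negative part is at most $C(\Pi/G)(Y)$, whose mean is $C$. Hence $\|\Psi_\chi(\tilde Z)\|_{L^2}\leq CN^2$ and
\[|A''_\chi|\leq C\ell^3\cdot N\cdot\ell^{-2}\cdot N^2\leq C\;.\]
Inserting Steps 3--5 into \eqref{eq:three-terms} and using \eqref{eq:scales} proves the lemma.
\end{proof}

\section{Convergence to the Euler equations}\label{sec:convergence}

The remaining ingredient is that collisions keep the gas close to local equilibrium, so that the truncated current $\cJ_t$ is small.

\begin{proposition}[Local equilibrium]\label{prop:local-eq}
Assume \eqref{eq:standing}. Then
\[
|\cJ_t|\leq\frac w\eps D_t+CVH_t+CV^{5+s}N^{1-\alpha}\;.
\]
\end{proposition}

We deduce the main theorem first and prove the proposition afterwards.

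\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: Initial laws satisfying \eqref{eq:standing}.}
Propositions \ref{prop:balance} and \ref{prop:local-eq} and Lemma \ref{lem:weighted} give
\[
\ddt\cR_t\leq CV\cR_t+CV^{5+s}N^{1-\alpha}\;.
\]
By Lemma \ref{lem:blur}(iv) we have $\cR_0\leq CN^{1-\alpha}$. Gronwall's lemma yields
\[
H_t\leq w^{-1}\cR_t\leq e^{CV}N^{1-\alpha}\qquad\text{for all }t\in[0,T]\;.
\]
For large $N$ this is at most $N$. Now \eqref{eq:main-lln} follows from \eqref{eq:lln}, applied to $F_t$, and \eqref{eq:unblur}.

\smallskip
\emph{Step 2: General initial laws.}
Assume only \eqref{eq:prepared}, and let $\Omega=\{|\bv|\leq N\}$. This set and its complement are invariant under the dynamics. For a small constant $c_0>0$,
\[
\int\exp\big(c_0|\bv|^2\one_{\Omega^c}\big)M_0^{\otimes N}\leq1+e^{-c_0N^2}C^N\leq2\;.
\]
So \eqref{eq:ent-ineq} gives $\E[|\bv|^2\one_{\Omega^c}]\leq CN^{1-\alpha}$. Consequently $\mu_0(\Omega)\geq\frac12$, and $\Omega^c$ contributes at most $CN^{-\alpha}$ to the left side of \eqref{eq:main-lln}. Splitting the entropy over $\Omega$ and $\Omega^c$, we have
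\[
\mu_0(\Omega)\,\cH\big(\mu_0(\cdot\,|\Omega)\big|M_0^{\otimes N}\big)\leq\cH(\mu_0|M_0^{\otimes N})+\log2\;.
\]
Thus the conditioned law satisfies \eqref{eq:standing}, and Step 1 applies to it. This proves \eqref{eq:main-lln}.

\smallskip
\emph{Step 3: Convergence of the entropy.}
Put $\delta_t=\frac1N\E\sum_i\log M_t(z_i(t))-\int M_t\log M_t$. By \eqref{eq:second-law}, and since $\int M_t\log M_t$ is constant,
\[
\frac1N\cH(\mu_t|M_t^{\otimes N})\leq\frac1N\cH(\mu_0|M_0^{\otimes N})+\delta_0-\delta_t\;.
\]
A fixed multiple of $\log M_t$ is an admissible test function in \eqref{eq:main-lln}. This bounds $|\delta_0|$ and $|\delta_t|$ and gives \eqref{eq:main-entropy}.\qed

\subsection{Proof of Proposition \ref{prop:local-eq}}

In this proof all positions and velocities are those of $\tilde Z_t$, which has density $F=F_t$, and we omit the tildes. In Steps 1--3 we fix a grid $\cQ$ of mesh $L$. Let $D^\cQ$ be defined as $D_t$, with $a_{ij}^\cQ$ in place of $a_{ij}$, so that $D_t=\mathbf ED^\cQ$.

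For a non-empty cell $Q$, let $[\,\cdot\,]$ denote the average over the particles in $Q$, and $[\![\,\cdot\,]\!]$ the average over all $n_Q^2$ ordered pairs $(c,c_*)$ of their peculiar velocities. Let $\mathsf U_Q$ and $\mathsf g_Q$ be the values of $\theta\nabla u$ and $\sqrt\theta\nabla\theta$ at the centre of $Q$, and put $\mathsf j=\one_{\{|c|\leq V\}}$. By \eqref{eq:TlogM},
\begin{equation}\label{eq:freeze}
\Big|\cJ_t-\E\sum_Qn_Q\big[\,\mathsf j\,(\mathsf U_Q:\sS+\mathsf g_Q\cdot\sq)\big]\Big|\leq CNLV^3\;.
\end{equation}

\smallskip
\emph{Step 1: Reduction to a pair observable.}
Set
\[
m_0=[\mathsf j]\;,\quad m_1=[\mathsf jc]\;,\quad m_2=[\mathsf j\,c\otimes c]\;,\quad m_3=[\mathsf j|c|^2c]\;,\quad\epsilon_Q=\big[|c|^2\one_{\{|c|>V/2\}}\big]\;.
\]
Expanding the products gives
\begin{align*}
\tfrac12[\![\,\mathsf j\,\mathsf j_*\,\sS(c-c_*)]\!]&=m_0[\mathsf j\,\sS]-\sS(m_1)\;,\\
\tfrac d{4(d-1)}[\![\,\mathsf j\,\mathsf j_*\,\sS(c-c_*)(c+c_*)]\!]&=\tfrac12m_0m_3-\tfrac{d+1}{2(d-1)}(\tr m_2)\,m_1+\tfrac1{d-1}m_2m_1\;.
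\end{align*}
If $m_0$ is replaced by $1$ and $m_2$ by $I$, the last right side becomes $\frac12(m_3-(d+2)m_1)=[\mathsf j\,\sq]$. Note also that $0\leq1-m_0\leq\epsilon_Q/V^2$.

Let $\psi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and define
\[
\Xi_Q(c,c_*)=\psi\Big(\frac{|c|^2+|c_*|^2}{V^2}\Big)\Big(\tfrac12\mathsf U_Q:\sS(c-c_*)+\tfrac d{4(d-1)}\,\mathsf g_Q\cdot\sS(c-c_*)(c+c_*)\Big)\;.
\]
The cutoff $\psi$ differs from $\mathsf j\,\mathsf j_*$ only if both speeds are at most $V$ and one of them exceeds $V/2$. Altogether we obtain
\begin{equation}\label{eq:pair}
\Big|\big[\,\mathsf j\,(\mathsf U_Q:\sS+\mathsf g_Q\cdot\sq)\big]-[\![\Xi_Q]\!]\Big|\leq C\big(|m_1|^2+|m_1||m_2-I|+V\epsilon_Q\big)\;.
\end{equation}

\smallskip
\emph{Step 2: The remainder is controlled by the entropy.}
Let $\beta(y)=\min\{y,y^2\}$ and
\[
K_Q=\big|[c]\big|^2+\beta\big(\big|[c\otimes c]-I\big|\big)\;.
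\]
Since $|m_1|\leq V$, we have $|m_1||m_2-I|\leq|m_1|^2+V\beta(|m_2-I|)$. From $|m_1-[c]|\leq\epsilon_Q/V$ and $|m_1|\leq V$ we get $|m_1|^2\leq|[c]|^2+2\epsilon_Q$. Further, $|m_2-[c\otimes c]|\leq\epsilon_Q$ and $\beta$ is $2$-Lipschitz. So the right side of \eqref{eq:pair} is at most $CV(K_Q+\epsilon_Q)$.

Under $M_t^{\otimes N}$, and given the positions, the $c_i$ are independent standard Gaussian vectors. By Bernstein's inequality \cite[Cor.~2.8.3]{Ver18}, applied to each entry of $[c]$ and $[c\otimes c]-I$, the conditional probability that $n_QK_Q\geq y$ is at most $Ce^{-y/C}$, uniformly in $n_Q$. The cells are conditionally independent and their number is $L^{-d}$. Hence, for a small constant $c_0>0$,
\[
\log\int\exp\Big(c_0\sum_Qn_QK_Q\Big)M_t^{\otimes N}\leq CL^{-d}\;.
\]
With \eqref{eq:ent-ineq} and \eqref{eq:tail} we conclude that
\begin{equation}\label{eq:remainder}
\E\sum_Qn_Q(K_Q+\epsilon_Q)\leq C\big(H_t+L^{-d}\big)\;.
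\end{equation}

\smallskip
\emph{Step 3: The pair observable is controlled by the dissipation.}
For a particle in $Q$, let $\hat c$ be its peculiar velocity computed with the values of $u$ and $\theta$ at the centre of $Q$. Then $|c-\hat c|\leq CL\min\{\ip{c},\ip{\hat c}\}$. The function $\Xi_Q$ has Lipschitz constant $CV^2$ and is supported in the ball of radius $V$. So, for $x_i,x_j\in Q$, replacing $\Xi_Q(c_i,c_j)$ by $\Xi_{ij}(\bz):=\Xi_Q(\hat c_i,\hat c_j)$ causes an error of at most $CLV^3$.

A collision preserves $\hat c_i+\hat c_j$ and $|\hat c_i|^2+|\hat c_j|^2$, and it reflects $\hat c_i-\hat c_j$ in the hyperplane $\omega^\perp$. From $\int(k\cdot\omega)^2\,\omega\otimes\omega\dd\omega=\frac{|k|^2I+2k\otimes k}{d(d+2)}$ one finds
\[
\int\sS\big(k-2(k\cdot\omega)\omega\big)\dd\omega=\frac{d-2}{d+2}\,\sS(k)\;.
\]
Hence $\Xi_{ij}=\frac{d+2}4\int(\Xi_{ij}-\Xi_{ij}\circ R_{ij}^\omega)\dd\omega$. Symmetrizing with the involution $R_{ij}^\omega$ gives
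\[
\E\sum_{i,j}a_{ij}^\cQ\,\Xi_{ij}=\frac{d+2}8\sum_{i,j}\iint a_{ij}^\cQ\big(F-F\circ R_{ij}^\omega\big)\big(\Xi_{ij}-\Xi_{ij}\circ R_{ij}^\omega\big)\dd\omega\dd\bz\;.
\]
Put $k=v_i-v_j$. The last factor is at most $CV^2|k\cdot\omega|$ in absolute value, and it vanishes unless $|k|\leq CV$. By Assumption \ref{ass:kernel}, its square is at most $CV^{5+s}B(k,\omega)$. We factor the difference $F-F\circ R_{ij}^\omega$ into the difference and the sum of the square roots. The Cauchy--Schwarz inequality and $\sum_{i,j}a_{ij}^\cQ=N$ then yield
\begin{equation}\label{eq:pair-diss}
\Big|\E\sum_Qn_Q[\![\Xi_Q]\!]\Big|\leq C\big(NV^{5+s}D^\cQ\big)^{1/2}+CNLV^3\;.
\end{equation}

\smallskip
\emph{Step 4: Averaging over the grid.}
By \eqref{eq:freeze}--\eqref{eq:pair-diss}, for every grid,
\[
|\cJ_t|\leq C\big(NV^{5+s}D^\cQ\big)^{1/2}+CV\big(H_t+L^{-d}\big)+CNLV^3\;.
\]
We average this over the grid, conditioned on the event $\{NL^d\geq N^\alpha\}$ of probability $\kappa$. On this event $L^{-d}\leq N^{1-\alpha}$. The conditional means of $D^\cQ$ and $L$ are at most $D_t/\kappa$ and $r/\kappa$. By Jensen's and Young's inequalities,
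\[
|\cJ_t|\leq\frac w\eps D_t+C\frac\eps\kappa NV^{5+s}+CV\big(H_t+N^{1-\alpha}\big)+C\frac r\kappa NV^3\;.
\]
The claim now follows from \eqref{eq:scales}.\qed

\end{document}
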